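\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\numberwithin{equation}{section}

\newcommand{\nc}{\newcommand}
\nc{\ssec}{\subsection}
\nc{\sssec}{\subsubsection}
\nc{\on}{\operatorname}
\nc{\Dmod}{\on{D-mod}}
\nc{\psId}{\on{Ps-Id}}
\nc{\Bun}{\on{Bun}}
\nc{\Higgs}{\on{Higgs}}
\nc{\Hitch}{\on{Hitch}}
\nc{\Hom}{\on{Hom}}
\nc{\RHom}{\on{RHom}}
\nc{\Ext}{\on{Ext}}
\nc{\Sym}{\on{Sym}}
\nc{\ind}{\on{ind}}
\nc{\Av}{\on{Av}}
\nc{\gr}{\on{gr}}
\nc{\sing}{\on{SS}}
\nc{\co}{{\on{co}}}
\nc{\BD}{\mathbb D}
\nc{\BG}{\mathbb G}
\nc{\BA}{\mathbb A}
\nc{\CA}{\mathcal A}
\nc{\CC}{\mathcal C}
\nc{\CE}{\mathcal E}
\nc{\CF}{\mathcal F}
\nc{\CK}{\mathcal K}
\nc{\CM}{\mathcal M}
\nc{\CN}{\mathcal N}
\nc{\CO}{\mathcal O}
\nc{\CS}{\mathcal S}
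\nc{\CT}{\mathcal T}
\nc{\CV}{\mathcal V}
\nc{\CX}{\mathcal X}
\nc{\CY}{\mathcal Y}
\nc{\CZ}{\mathcal Z}
\nc{\fg}{\mathfrak g}
\nc{\sfp}{\mathsf p}
\nc{\sfq}{\mathsf q}

\begin{document}

\title{Miraculous duality and the properness of the Hitchin map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a smooth stack is miraculous whenever its cotangent stack carries a suitably proper
Hitchin map, and that the resulting duality is local over the Hitchin base. This contains Gaitsgory's
theorem for $\Bun_G$. We also determine which integral Harder--Narasimhan truncations of
$\Bun_{SL_2}$ and $\Bun_{SL_3}$ are miraculous.
\end{abstract}

\maketitle

\section*{Introduction}

\ssec{Context and main results}

\sssec{}

Fix an algebraically closed field $k$ of characteristic $0$, a connected reductive group $G$, and
a smooth projective connected curve $X$ of genus $g$.

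For an algebraic stack $\CY$, the kernel $(\Delta_\CY)_!(k_\CY)$ defines Drinfeld's
pseudo-identity functor
$$\psId_{\CY,!}:\Dmod(\CY)_\co\to \Dmod(\CY).$$
When $\CY$ is truncatable, its source is the category dual to $\Dmod(\CY)$. If moreover the functor is an
equivalence, $\CY$ is called \emph{miraculous}. (These notions come from \cite{DrGa2} and are recalled in
Sect.~\ref{s:formal}.) The main result of \cite{Ga1} is:

\begin{thm}[Gaitsgory] \label{t:Ga}
$\Bun_G$ is miraculous.
\end{thm}

Its proof is automorphic. It treats the Eisenstein objects by a functional equation and the cuspidal
ones by the Vinberg compactification of the diagonal. We will show that Theorem~\ref{t:Ga}
is an instance of a theorem about general smooth stacks, whose hypothesis concerns the cotangent stack.

\sssec{A microlocal criterion}

Call a quasi-compact morphism $\CX\to\CX'$ \emph{cohomologically proper} (cf.~\cite{HP}) if, for every affine scheme
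$T$ of finite type mapping to $\CX'$, each cohomology group of each coherent sheaf on
$\CX\times_{\CX'}T$ is a finitely generated $\CO(T)$-module. This property survives base change and
restriction to closed substacks of $\CX$.

For a smooth stack $\CY$, let
$$\Lambda_\CY\subset T^*\CY\times T^*\CY$$
be the singular support of $(\Delta_\CY)_!(k_\CY)$, with the sign of the first covector reversed.
For a separated scheme this is the diagonal. So the hypothesis of the next theorem is a weak form of
separatedness of $T^*\CY$.

\begin{thm} \label{t:criterion}
Let $\CY$ be a smooth quasi-compact stack with affine automorphism groups. If the second projection
$\Lambda_\CY\to T^*\CY$ is cohomologically proper, then $\CY$ is miraculous.
\end{thm}

\sssec{Hitchin-proper stacks} \label{sss:admissible}

One can apply this without computing $\Lambda_\CY$. Let $\CY$ be a smooth stack, and let
$\chi:T^*\CY\to B$ be a morphism to a separated scheme. Call a quasi-compact open $U\subset \CY$
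\emph{admissible} if:
\begin{enumerate}
\item[(i)] $\chi:T^*U\to B$ is cohomologically proper;
\item[(ii)] $U=Z/H$, for a smooth separated scheme $Z$ and an affine algebraic group $H$, and
$\chi$ extends from $Z\times_U T^*U\subset T^*Z$ to an $H$-invariant morphism
$T^*Z\to B'$, where $B'$ is a separated scheme containing $B$ as a closed subscheme.
\end{enumerate}
We say that $(\CY,\chi)$ is \emph{Hitchin-proper} if $\CY$ is a directed union of admissible opens.

For a closed conical $\Sigma\subset T^*\CY$, let $\Dmod_\Sigma(\CY)$ be the category of D-modules
with singular support in $\Sigma$. Let $\Dmod_\Sigma(\CY)_\co\subset\Dmod(\CY)_\co$ be generated
under colimits by the images of $\Dmod_\Sigma(U)$, for $U$ admissible. Our main result is:

\begin{thm} \label{t:main}
Let $(\CY,\chi)$ be Hitchin-proper. Then:
\begin{enumerate}
\item[(a)] Admissible opens are co-truncative; in particular, $\CY$ is truncatable.
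\item[(b)] $\CY$ is miraculous.
\item[(c)] For every closed $A\subset B$ such that $\Sigma=\chi^{-1}(A)$ is conical, $\psId_{\CY,!}$
restricts to an equivalence
$$\Dmod_\Sigma(\CY)_\co\to\Dmod_\Sigma(\CY).$$
\end{enumerate}
\end{thm}

It applies to the stack of bundles because of the following:

\begin{thm} \label{t:BunG}
The stack $\Bun_G$, equipped with the usual Hitchin map $T^*\Bun_G\to\Hitch_G$, is Hitchin-proper.
\end{thm}

Thus miraculous duality on $\Bun_G$ holds over \emph{every} closed conical subset $A$ of the Hitchin base.
The case $A=\Hitch_G$ is Theorem~\ref{t:Ga}, and point (a) gives the main theorem of \cite{DrGa2}.
Neither of these two theorems is used in the proof, and neither are Eisenstein series or the Vinberg semi-group.

Theorem~\ref{t:main} also applies to stacks unrelated to curves. For instance, $H\backslash G/P$ is miraculous for
every reductive subgroup $H\subset G$ and every parabolic $P$ (Corollary~\ref{c:flags}).

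\ssec{The range of miraculous truncations}

\sssec{}

For a dominant rational coweight $\theta$, let $\Bun_G^{\leq\theta}$ be the open substack of bundles of
Harder--Narasimhan type $\leq\theta$. Call $\theta$ \emph{deep} if
$\langle\theta,\check\alpha_i\rangle\geq 2g-2$ for all simple roots $\check\alpha_i$.
By \cite{DrGa2}, Theorem~\ref{t:Ga} is equivalent to the assertion that $\Bun_G^{\leq\theta}$ is miraculous
for all deep $\theta$.

It is natural to ask whether the word ``deep'' can be removed. It can for $SL_2$. It cannot for $SL_3$,
where we find the exact range.

\begin{thm} \label{t:range} \hfill
\begin{enumerate}
\item[(a)] For $G=SL_2$ or $GL_2$, the stack $\Bun_G^{\leq\theta}$ is miraculous for every dominant $\theta$.
\item[(b)] For $G=SL_3$ and an integral dominant $\theta=(a,b,c)$, the stack $\Bun_G^{\leq\theta}$ is miraculous
if and only if $\theta=0$ or $\min(a-b,\,b-c)\geq 2g-3$.
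\end{enumerate}
\end{thm}

\ssec{Relation to earlier work}

\sssec{}

For constructible sheaves on $\Bun_G$, the case $A=\{0\}$ of Theorem~\ref{t:main}(c) is due to \cite{AGKRRV}.
Analogs of Theorem~\ref{t:Ga} are known for twisted Betti sheaves \cite{Bo} and for stacks of coherent
sheaves on a curve \cite{Yu}. The functor $\psId_{\Bun_G,!}$ is related to Deligne--Lusztig duality in \cite{Ch}.
Stacks with finitely many points are miraculous by \cite{GY}; this covers $H\backslash G/P$ when the number of
orbits is finite.

Our starting point is the theorem of \cite{Ga2} that it suffices for $\psId_{\CY,!}$ to preserve compactness.
We check this on associated graded objects, an idea familiar from the theory of dualizing complexes over
filtered algebras \cite{YZ}. The bound on $\Lambda_\CY$ comes from Ginzburg's limit formula \cite{Gi}.
The weight argument in Sect.~\ref{s:Higgs} is that of Teleman \cite{Te} and Halpern-Leistner \cite{HL};
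see \cite[Sect.~3]{CW} for a closely related finiteness statement.

\sssec{What is not proved}

The condition of Theorem~\ref{t:criterion} is not necessary. The stack $\mathbb P^1/\BG_a$ has two points, so it is miraculous.
But the delta function at $(\infty,\infty)$ is a constituent of its kernel, so some fibers of $\Lambda_\CY\to T^*\CY$
contain $\BA^1\times B\BG_a$ as a closed substack.

We do not know whether condition (ii) can be omitted from Theorem~\ref{t:main}. We also do not classify the miraculous
truncations for general $G$.

\ssec{Structure of the paper}

Sect.~\ref{s:formal} collects the formal properties of the pseudo-identity functor. In Sect.~\ref{s:micro} we
bound the singular support of its kernel and prove Theorems~\ref{t:criterion} and \ref{t:main}.
Sect.~\ref{s:Higgs} contains the proof of Theorem~\ref{t:BunG}, and Sect.~\ref{s:range} that of
Theorem~\ref{t:range}.

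\ssec{Conventions}

For DG categories and D-modules we follow \cite{DrGa1,DrGa2}. Stacks are algebraic and locally of finite type, with affine
automorphism groups. Cotangent stacks are classical. A \emph{chart} is a smooth map from an affine scheme.
We suppress the shifts and line bundle twists caused by passing between left and right D-modules.

A complex is \emph{coherent} if it is bounded with coherent cohomologies. It belongs to $\Dmod_\Sigma$ if, on every
chart, all coherent submodules of its cohomologies have singular support in $\Sigma$. A functor has
\emph{bounded amplitude} if it is left t-exact up to a shift and right t-exact up to a shift.

\section{Formal properties of the pseudo-identity functor} \label{s:formal}

\ssec{Recollections}

\sssec{}

Let $U$ be a smooth quasi-compact stack. We use the following facts from \cite{DrGa1}.

The forgetful functor $\Dmod(U)\to\on{QCoh}(U)$ has a left adjoint $\ind$. The objects $\ind(\CV)$, for
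coherent sheaves $\CV$, are compact generators. Compact objects are coherent and are preserved by Verdier duality $\BD$.
For compact $\CF$, the functor $\RHom(\CF,-)$ has bounded amplitude.

For every coherent $\CF$ and every $n$ there is a triangle
\begin{equation} \label{e:approx}
\CF_n\to\CF\to\CF'_n,\qquad \CF_n \text{ compact},\quad \CF'_n\in\Dmod(U)^{\leq -n}.
\end{equation}
Hence a functor of bounded amplitude that preserves compactness also preserves coherence.

Continuous functors $\Phi:\Dmod(U_1)\to\Dmod(U_2)$ correspond to kernels $\CK\in\Dmod(U_1\times U_2)$.
For compact $\CF$ one has
\begin{equation} \label{e:kernel}
\RHom(\CM,\Phi(\BD\CF))\simeq\RHom(\CF\boxtimes\CM,\CK).
\end{equation}

\sssec{} \label{sss:co}

For a general smooth $\CY$, the category $\Dmod(\CY)_\co$ is the colimit of the categories $\Dmod(U)$ under $*$-direct images,
where $j:U\hookrightarrow\CY$ runs through the quasi-compact opens. Write $j_{\co,*}$ for the structure functors.
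For quasi-compact $\CY$ this colimit is $\Dmod(\CY)$.

An open $U$ is \emph{co-truncative} if the $*$-direct image from $U$ to any larger quasi-compact open preserves compactness.
In this case $j_!$ is defined on all of $\Dmod(U)$, and
\begin{equation} \label{e:j}
\psId_{\CY,!}\circ j_{\co,*}\simeq j_!\circ\psId_{U,!},
\end{equation}
since both sides have kernel $(\on{id}\times j)_!(\Delta_U)_!(k_U)$. The stack $\CY$ is \emph{truncatable} if
such opens cover it.

\sssec{}

We will need the following two general results, \cite[Corollary 6.7.2]{Ga2} and \cite[Lemma 4.5.7]{DrGa2}.

\begin{thm} \label{t:formal} \hfill
\begin{enumerate}
\item[(a)] A quasi-compact stack $U$ is miraculous if $\psId_{U,!}$ preserves compactness.
\item[(b)] A truncatable stack is miraculous if and only if all its quasi-compact co-truncative opens are.
\end{enumerate}
\end{thm}

The functor $\psId_{U,!}$ is self-dual, because its kernel is symmetric. So, in the situation of (a),
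\cite[Lemma 1.5.3]{Ga2} gives
\begin{equation} \label{e:inverse}
\psId_{U,!}^{-1}(\CF)\simeq\BD\circ\psId_{U,!}\circ\BD(\CF)\quad\text{for compact }\CF.
\end{equation}

\ssec{Compactness and coherence}

\sssec{} \label{sss:two opens}

Let $U_1,U_2$ be quasi-compact opens in a smooth stack $\CY$. Let $\CK$ be the restriction of
$(\Delta_\CY)_!(k_\CY)$ to $U_1\times U_2$, and let
$$\Phi_{U_1,U_2}=j_2^*\circ\psId_{\CY,!}\circ(j_1)_{\co,*}$$
be the corresponding functor. Thus $\Phi_{U,U}=\psId_{U,!}$. For a chart $S\to U_2$, denote by $\CK_S$ the
pull-back of $\CK$ to $U_1\times S$.

\begin{lem} \label{l:bounded}
The functor $\Phi=\Phi_{U_1,U_2}$ has bounded amplitude. If it sends compact objects to coherent ones,
then it preserves compactness.
\end{lem}

\begin{proof}
By base change, $\CK_S$ is the $!$-direct image of the constant sheaf on the scheme $U_1\times_\CY S$. It is
therefore compact. The global sections of $\Phi(\CF)|_S$ are $\RHom(\BD\CK_S,\CF\boxtimes D_S)$, which gives
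the first assertion.

Let $\CF$ be compact, and suppose that $\CN=\Phi(\BD\CF)$ is coherent. Put $\Phi'=\Phi_{U_2,U_1}$. By \eqref{e:kernel},
$$\Ext^i(\CM,\CN)\simeq\Ext^i(\CF,\Phi'(\BD\CM))$$
for compact $\CM$. The same holds for coherent $\CM$: for fixed $i$ and large $n$, neither side changes
when $\CM$ is replaced by its approximation $\CM_n$ from \eqref{e:approx}.

For $\CM$ in the heart, the right side vanishes once $i$ exceeds a constant independent of $\CM$.
By Verdier duality the same is true of $\Ext^i(\BD\CN,\CM)$. Thus, in the triangle \eqref{e:approx} for $\BD\CN$,
the second arrow is zero for large $n$. So $\BD\CN$ is a retract of a compact object, and $\CN$ is compact.
\end{proof}

If $U$ is miraculous, then $\psId_{U,!}^{-1}$ has bounded amplitude too, since it is both left and right adjoint
to $\psId_{U,!}$. In particular, both functors preserve coherence.

\ssec{Approximation with prescribed singular support}

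\sssec{}

Let $U=Z/H$ with $Z$ a smooth separated scheme. The forgetful functor from $\Dmod(U)$ to the category of \emph{weakly}
$H$-equivariant D-modules on $Z$ has a left adjoint $\Av$. It is given by the Chevalley complex
$\CM\otimes\bigwedge^\bullet\on{Lie}(H)$, placed in non-positive degrees. For coherent $\CM$ we have
\begin{equation} \label{e:Av}
\RHom(\Av(\CM),\CN)\simeq R\Gamma(H,\RHom_{D_Z}(\CM,\CN)),
\end{equation}
so $\Av(\CM)$ is compact.

Fix a closed conical $\Sigma\subset T^*U$. Let $\mathbf T_\Sigma$ be the thick subcategory generated by the objects $\Av(\CM)$,
for $\CM$ coherent in the heart of $\Dmod_\Sigma(U)$.

\begin{lem} \label{l:Sigma}
The category $\mathbf T_\Sigma$ consists of the compact objects of $\Dmod(U)$ that lie in $\Dmod_\Sigma(U)$;
in particular, it is stable under $\BD$. A continuous functor of bounded amplitude that sends
$\mathbf T_\Sigma$ to $\Dmod_{\Sigma'}(U')$ sends all of $\Dmod_\Sigma(U)$ there.
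\end{lem}

\begin{proof}
For coherent $\CF\in\Dmod_\Sigma(U)$, the co-unit $\Av(\CF)\to\CF$ is surjective on the top cohomology.
Its cone is coherent, lies in $\Dmod_\Sigma(U)$, and has smaller top degree. Iterating, we obtain
triangles \eqref{e:approx} with $\CF_n\in\mathbf T_\Sigma$. A compact $\CF$ is a retract of some $\CF_n$,
which proves the first assertion.

The same triangles prove the second assertion for coherent objects. It extends to the heart by continuity, and to all
complexes by boundedness of the amplitude.
\end{proof}

\section{Interaction with singular support} \label{s:micro}

\ssec{The singular support of the kernel}

\sssec{}

Recall \cite[Theorem 3.2]{Gi}. Let $f$ be a function on a smooth variety, $j$ the embedding of $\{f\neq0\}$,
and $\CM$ a regular holonomic D-module on $\{f\neq 0\}$. Then $\sing(j_*\CM)$ is the fiber at $s=0$ of the closure of
$$\{(\xi+s\cdot d\log f,\ s)\ :\ \xi\in\sing(\CM),\ s\neq0\}.$$
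By duality, the same holds for $j_!\CM$.

\begin{prop} \label{p:orbit}
Let $U=Z/H$, with $Z$ a smooth separated scheme and $H$ affine. Then the preimage of $\Lambda_U$ in
$T^*Z\times T^*Z$ lies in the closure $R$ of the orbit relation $\{(\xi,u\cdot\xi):\xi\in T^*Z,\ u\in H\}$.
\end{prop}

\begin{proof}
The graph $\Gamma\subset H\times Z\times Z$ of the action is smooth, and it is closed because $Z$ is separated.
Let $\delta_\Gamma$ be its delta module. Choose a smooth projective compactification $\overline H$ of $H$.
Its boundary is a divisor, since $H$ is affine. The pull-back of $(\Delta_U)_!(k_U)$ to $Z\times Z$ is
$\on{pr}_*j_!(\delta_\Gamma)$, where
$$H\times Z\times Z\overset{j}\hookrightarrow\overline H\times Z\times Z\overset{\on{pr}}\longrightarrow Z\times Z.$$

Let $\rho:T^*(\overline H\times Z\times Z)\to T^*Z\times T^*Z$ be the projection, followed by the change of sign in the
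first factor. By Kashiwara's estimate for projective direct images, it suffices to show that
$\rho(\sing(j_!\delta_\Gamma))\subset R$.

The map $\rho$ sends the conormal bundle of $\Gamma$ into the orbit relation. A local equation $f$ of the boundary can be
pulled back from $\overline H$, and then $\rho$ is unchanged by adding $s\cdot d\log f$. Since $\rho^{-1}(R)$ is closed,
Ginzburg's formula gives the inclusion.
\end{proof}

\begin{cor} \label{c:over B}
If $U$ satisfies condition \emph{(ii)} of Sect.~\ref{sss:admissible}, then $\Lambda_U\subset T^*U\times_BT^*U$.
\end{cor}

\begin{proof}
The subset $T^*Z\times_{B'}T^*Z$ is closed and contains the orbit relation.
\end{proof}

\ssec{Finiteness}

\sssec{}

Let $S$ be a smooth affine scheme and $\widetilde D_S=\bigoplus_n D_S^{\leq n}\hbar^n$ the Rees algebra.
For a complex $C$ of graded $\widetilde D_S$-modules, let $\gr C$ and $C_1$ be the cones of $\hbar$ and of $\hbar-1$.
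These are complexes of modules over $\CO(T^*S)$ and $D_S$, respectively. The following lemma is standard.

\begin{lem} \label{l:Rees}
Suppose that, for all $i$, the grading of $H^i(C)$ is bounded below and $H^i(\gr C)$ is finitely generated.
Then $H^i(C_1)$ is coherent, and
$$\sing(H^i(C_1))\subset\on{supp}H^i(\gr C).$$
Equality holds away from the supports of $H^{i-1}(\gr C)$ and $H^{i+1}(\gr C)$.
\end{lem}

\begin{proof}
Write $H^i=H^i(C)$, and let $H^i[\hbar]$ be the kernel of $\hbar$ on it. We have exact sequences
$$0\to H^i/\hbar\to H^i(\gr C)\to H^{i+1}[\hbar]\to0.$$
By the graded Nakayama lemma, $H^i$ is finitely generated. Let $T^i\subset H^i$ be the $\hbar$-power torsion.
Then $H^i/T^i$ is the Rees module of a good filtration on $H^i(C_1)$, and we have an exact sequence
$$0\to T^i/\hbar\to H^i/\hbar\to\gr H^i(C_1)\to0.$$
This gives the inclusion.

As $T^i$ is killed by a power of $\hbar$, the modules $T^i/\hbar$ and $H^i[\hbar]$ have
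the same support. It lies in the supports of both $H^{i}(\gr C)$ and $H^{i-1}(\gr C)$. Applying this to $T^i$ and $T^{i+1}$,
we get the equality.
\end{proof}

\sssec{}

Call a closed conical $\Sigma\subset T^*\CY$ \emph{stable} if $(\xi,\eta)\in\Lambda_\CY$ and $\xi\in\Sigma$
imply $\eta\in\Sigma$. In the setting of Sect.~\ref{sss:two opens} we have:

\begin{prop} \label{p:finite}
Suppose that $\Lambda_\CY\cap(T^*U_1\times T^*U_2)$ is cohomologically proper over $T^*U_2$.
\begin{enumerate}
\item[(a)] The functor $\Phi=\Phi_{U_1,U_2}$ preserves compactness.
\item[(b)] If $U_1=Z/H$ with $Z$ smooth and separated, and $\Sigma$ is stable, then $\Phi$ sends $\Dmod_\Sigma(U_1)$
to $\Dmod_\Sigma(U_2)$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix a chart $S\to U_2$. The complex $\CK_S$ is coherent. Let $\CN$ be one of its cohomology modules.
A coherent $\CO$-submodule generating $\CN$ determines a good filtration. Denote the Rees module by $\widetilde\CN$.
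Then $\gr\CN$ is a coherent sheaf on $T^*U_1\times T^*S$, supported on $\sing(\CK_S)$.

The hypothesis and d\'evissage give:
\begin{itemize}
\item[($*$)] every coherent sheaf on $T^*U_1\times T^*S$ that is set-theoretically supported on $\sing(\CK_S)$ has
finitely generated cohomology over $\CO(T^*S)$.
\end{itemize}

(a) By Lemma~\ref{l:bounded}, it is enough to show that $\Phi(\BD\ind(\CV))$ is coherent for a coherent sheaf $\CV$ on $U_1$.
This object is bounded, and its pull-back to $S$ is $\RHom_{\CO_{U_1}}(\CV,\CK_S)$. We may replace $\CK_S$ by $\CN$.

Put $C=\RHom_{\CO_{U_1}}(\CV,\widetilde\CN)$. Its grading is bounded below. Since $\CV$ is perfect,
$$C_1=\RHom_{\CO_{U_1}}(\CV,\CN),\qquad \gr C=R\Gamma(T^*U_1\times T^*S,\CV^\vee\otimes\gr\CN).$$
Now apply ($*$) and Lemma~\ref{l:Rees}.

(b) By Lemma~\ref{l:Sigma}, it is enough to treat the objects $\BD\Av(\CM)$, with $\CM$ coherent in the heart of
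$\Dmod_\Sigma(U_1)$. By \eqref{e:Av}, the pull-back of $\Phi(\BD\Av(\CM))$ to $S$ is
$R\Gamma(H,\RHom_{D_Z}(\CM,\CK_S))$. Again we may replace $\CK_S$ by $\CN$.

Choose an equivariant good filtration on $\CM$ and put
$$C=R\Gamma(H,\RHom_{\widetilde D_Z}(\widetilde\CM,\widetilde\CN)).$$
Locally on $Z$, the module $\widetilde\CM$ has a finite resolution by finitely generated graded projective modules.
Hence the grading of $C$ is bounded below, $C_1$ is the complex we want, and
$$\gr C=R\Gamma(H,\RHom_{\CO_{T^*Z}}(\gr\CM,\gr\CN)).$$

The local Ext sheaves here are coherent on $(T^*Z/H)\times T^*S$. They are supported on the part of $\sing(\CK_S)$ whose
first coordinate lies in $\Sigma$. By ($*$) and the stability of $\Sigma$, the modules $H^i(\gr C)$ are finitely generated
and supported on the preimage of $\Sigma$. We conclude by Lemma~\ref{l:Rees}.
\end{proof}

\ssec{Proofs of Theorems \ref{t:criterion} and \ref{t:main}}

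\sssec{}

Theorem~\ref{t:criterion} follows from Proposition~\ref{p:finite}(a), with $U_1=U_2=\CY$, and Theorem~\ref{t:formal}(a). \qed

\sssec{}

Let $(\CY,\chi)$ be Hitchin-proper, and let $U\subset U'$ be admissible. By Corollary~\ref{c:over B} for $U'$, the set
$\Lambda_\CY\cap(T^*U\times T^*U')$ is closed in $T^*U\times_BT^*U'$. By condition (i) for $U$, it is cohomologically
proper over $T^*U'$. So $\Phi_{U,U'}$ preserves compactness.

Taking $U=U'$, we see that admissible opens are miraculous. The $*$-direct image from $U$ to $U'$ is
$\psId_{U',!}^{-1}\circ\Phi_{U,U'}$, so it preserves compactness. Every quasi-compact open lies in some $U'$, and
(a) follows.

Any quasi-compact co-truncative open of $\CY$ is a co-truncative open of an admissible one. Applying
Theorem~\ref{t:formal}(b) first to the latter and then to $\CY$, we obtain (b).

\sssec{}

Let $\Sigma=\chi^{-1}(A)$. It is stable by Corollary~\ref{c:over B}. By Proposition~\ref{p:finite}(b), all the functors
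$\Phi_{U,U'}$ preserve $\Dmod_\Sigma$. Hence $\psId_{\CY,!}$ maps $\Dmod_\Sigma(\CY)_\co$ to $\Dmod_\Sigma(\CY)$,
and it does so fully faithfully by (b).

By \eqref{e:inverse} and Lemma~\ref{l:Sigma}, the functor $\psId_{U,!}^{-1}$ also preserves $\Dmod_\Sigma(U)$.
For $\CF\in\Dmod_\Sigma(\CY)$, formula \eqref{e:j} gives
$$\CF\simeq\underset{U}{\on{colim}}\ j_!j^*\CF,\qquad
j_!j^*\CF\simeq\psId_{\CY,!}\circ j_{\co,*}\big(\psId_{U,!}^{-1}(j^*\CF)\big).$$
So $\CF$ lies in the image of $\Dmod_\Sigma(\CY)_\co$. This proves (c). \qed

\sssec{}

Here is a first application.

\begin{cor} \label{c:flags}
Let $H\to G$ be a homomorphism of reductive groups, $P\subset G$ a parabolic, and $Z_0$ a smooth affine $H$-variety.
Then $(Z_0\times G/P)/H$ is miraculous.
\end{cor}

\begin{proof}
The moment map of $G/P$ gives a proper $H$-equivariant morphism from $T^*(Z_0\times G/P)$ to the affine scheme
$Q=T^*Z_0\times\fg^*$. By Hilbert's finiteness theorem, the stack $Q/H$ is cohomologically proper over
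$\on{Spec}\CO(Q)^H$. Take the latter for both $B$ and $B'$.
\end{proof}

\section{The Hitchin map of $\Bun_G$} \label{s:Higgs}

\ssec{Higgs bundles}

\sssec{} \label{sss:level}

For an effective divisor $D$ on $X$, let $\Higgs_G^D$ be the stack of pairs $(E,\phi)$, where $E$ is a $G$-bundle and
$\phi\in H^0(X,\fg_E\otimes\Omega_X(D))$. Let $\Hitch_G^D$ be its Hitchin base. We omit $D$ when it is zero.
An invariant form on $\fg$ identifies $\Higgs_G$ with $T^*\Bun_G$.

Let $U\subset\Bun_G$ be a quasi-compact open. For large $D$, the bundles in $U$ with a trivialization over $D$ form a smooth
quasi-projective scheme $Z$ (see, e.g., \cite[Lemma 3.1]{Va}). We have $U=Z/H$ with $H=G(\CO_D)$.

A covector on $Z$ is a Higgs field with poles bounded by $D$, and $H$ changes only the trivialization. So we have $H$-invariant maps
$$T^*Z\to\Higgs^D_G\to\Hitch_G^D\supset\Hitch_G.$$
Thus $U$ satisfies condition (ii) of Sect.~\ref{sss:admissible}. It remains to arrange condition (i).

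\sssec{}

We use the following known facts. For (H1) and (H2), see \cite{DP} and \cite[Theorem 1]{FZ}. For (H3), see \cite{Fa}
and \cite[Sect.~6]{AHH}.

\begin{enumerate}
\item[(H1)] For a dominant rational coweight $\nu$, let $P$ be the standard parabolic whose Levi $M$ is the centralizer of $\nu$.
Let $\CZ^D_\nu$ be the stack of semistable $M$-Higgs bundles of slope $\nu$, and $\CS_\nu^D$ the stack of $P$-Higgs bundles whose Levi quotient
lies in $\CZ_\nu^D$. The maps $\CS^D_\nu\to\Higgs_G^D$ are locally closed embeddings, and their images partition $\Higgs_G^D$.

\item[(H2)] Let $(E,\phi)\in\CS^D_\nu$, and let $V$ be the irreducible representation of highest weight $\check\mu$.
The maximal slope of a $\phi$-invariant subbundle of $V_E$ is $\langle\nu,\check\mu\rangle$. Consequently, the union
$\Higgs_G^{\leq\theta}$ of the strata $\CS_\nu$ with $\nu\leq\theta$ is open.

\item[(H3)] The stack $\CZ_\nu$ has a good moduli space, which is proper over $\Hitch_M$.
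\end{enumerate}

Good moduli spaces are stable under base change, and the direct image to them is exact and preserves coherence \cite{Al}.
Also, $\Hitch_M\to\Hitch_G$ is finite. So (H3) implies that $\CZ_\nu$ is cohomologically proper over $\Hitch_G$.

\sssec{}

The finite unions of the opens $\Bun_G^{\leq\theta}$, with the $\theta$ deep and having distinct central parts, form a directed
cover of $\Bun_G$. Hence Theorem~\ref{t:BunG} follows from the next two statements.

\begin{lem} \label{l:deep}
We have $T^*\Bun_G^{\leq\theta}\subset\Higgs_G^{\leq\theta}$, with equality if $\theta$ is deep.
In particular, every $\Higgs_G^{\leq\theta}$ is quasi-compact.
\end{lem}

\begin{prop} \label{p:Higgs}
For every $\theta$, the map $\Higgs_G^{\leq\theta}\to\Hitch_G$ is cohomologically proper.
\end{prop}

\ssec{Proof of Lemma \ref{l:deep}}

Let $(E,\phi)\in\CS_\nu$, and let $\lambda$ be the Harder--Narasimhan type of $E$. By (H2), $\nu\leq\lambda$. This gives the inclusion.

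Suppose that $\theta$ is deep, $\nu\leq\theta$ and $\lambda\not\leq\theta$. Write $\lambda-\theta=\sum c_i\alpha_i$ in terms of
the simple coroots, and let $x\neq0$ be the sum of the terms with $c_i>0$. For an invariant scalar product we have
$(x,\lambda-\theta)\geq(x,x)>0$. So there is an $i$ with
$$c_i>0\quad\text{and}\quad\langle\lambda,\check\alpha_i\rangle>\langle\theta,\check\alpha_i\rangle\geq\max(0,2g-2).$$

The Harder--Narasimhan reduction of $E$ thus induces a reduction to the maximal parabolic $P_i$. The bundle associated with
$\fg/\on{Lie}(P_i)$ has all slopes less than $2-2g$, so $\phi$ preserves this reduction. Apply (H2) to the highest weight line for a multiple
of the $i$-th fundamental weight. We find that the coefficient of $\alpha_i$ in $\nu-\theta$ is at least $c_i$.
This contradicts $\nu\leq\theta$. \qed

\ssec{Proof of Proposition \ref{p:Higgs}}

\sssec{}

Let $\CX$ be a finite union of opens of the form $\Higgs_G^{\leq\theta}$. It suffices to show that coherent sheaves $\CF$ on $\CX\times\BA^N$
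have finitely generated cohomology over $\CO(\Hitch_G\times\BA^N)$. The factor $\BA^N$ plays no role in the argument, and we
drop it from the notation.

We use induction on the number of strata. Choose a maximal $\nu$ occurring in $\CX$. Then $\CS=\CS_\nu$ is closed in $\CX$, and its
complement is again a union of the above form. It remains to treat the local cohomology $R\Gamma_\CS(\CX,\CF)$.

Choose a central cocharacter $\gamma$ of $M$ whose weight decomposition $\fg=\bigoplus\fg_j$ satisfies
$\on{Lie}(P)=\bigoplus_{j\geq0}\fg_j$.

\sssec{A smooth ambient stack}

Take $D$ so large that $\CX$ lies in the open substack $W\subset\Higgs_G^D$ where $H^1(X,\fg_E\otimes\Omega_X(D))=0$.
This stack is smooth. Let $W_M\subset\CZ_\nu^D$ be the preimage of $W$, and $W_P\subset\CS_\nu^D$ the preimage of $W_M$.
We have the projection $\sfq:W_P\to W_M$ and its section $\iota$. Consider the complexes
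$$\CE_j=R\Gamma\big(X,(\fg_j)_E\xrightarrow{\on{ad}\phi}(\fg_j)_E\otimes\Omega_X(D)\big)[1]$$
on the smooth stack $W_M$. They are perfect of amplitude $[-1,0]$, and $\gamma$ acts on $\CE_j$ with weight $j$.

Filter the unipotent radical of $P$ by weights. This presents $\sfq$ as a composition of torsors under the
vector bundle stacks attached to the $\CE_j$, $j>0$. In particular $W_P$ is smooth.

By (H1), $W_P$ is locally closed in $W$, and it meets
$\Higgs_G$ exactly in $\CS$. Its normal bundle $N$ satisfies $\iota^*N\simeq\bigoplus_{j<0}\CE_j$.

\begin{lem} \label{l:weights}
Let $\CA$ be a perfect complex on $W_P$ supported on $\CS$. Then each $H^i(W_P,\CA)$ is finitely generated over $\CO(\Hitch_G^D)$.
All these groups vanish if the weights of $\iota^*\CA$ are negative.
\end{lem}

\begin{proof}
Conjugation by $\gamma$ contracts $P$ onto $M$. It defines a map $(\BA^1/\BG_m)\times W_P\to W_P$ that is the identity over $1$
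and $\iota\circ\sfq$ over $0$. Pulling $\CA$ back along this map gives a finite filtration of $\CA$ with subquotients
$\sfq^*(\CA_w)$, where $\CA_w$ is the weight $w$ part of $\iota^*\CA$. We have
$$R\Gamma(W_P,\sfq^*\CA_w)\simeq R\Gamma\big(W_M,\CA_w\otimes(\sfq_*\CO)_{-w}\big).$$

By the description of $\sfq$, the complex $\sfq_*\CO$ is built by exhaustive filtrations from the complexes
$\bigotimes_{j>0}\Sym^{m_j}(\CE_j^\vee)$. So $(\sfq_*\CO)_{-w}$ is perfect, and it is zero for $w<0$. Finally, $\CA_w$ is
supported on $\CZ_\nu$, which is cohomologically proper over $\Hitch_G$.
\end{proof}

\sssec{}

Choose an open $W^\circ\subset W$ that contains $W_P$ as a closed substack and does not meet $\Higgs_G\setminus\CX$.
Then $\CF$ gives a coherent sheaf on $W^\circ$, and $R\Gamma_\CS(\CX,\CF)=R\Gamma_{W_P}(W^\circ,\CF)$.

The powers of the ideal of $i:W_P\hookrightarrow W^\circ$ give an exhaustive filtration of this complex, with subquotients
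$$R\Gamma(W_P,\,i^!\CF\otimes\Sym^nN),\qquad n\geq0.$$
The complex $i^!\CF$ is perfect and supported on $\CS$, and the weights of $\iota^*N$ are negative.
By Lemma~\ref{l:weights}, the subquotients have finitely generated cohomology and vanish for large $n$.
This proves Proposition~\ref{p:Higgs}, and with it Theorem~\ref{t:BunG}. \qed

\section{Miraculous truncations} \label{s:range}

In this section $G$ is $SL_2$, $GL_2$ or $SL_3$, and $U=\Bun_G^{\leq\theta}$. For shallow $\theta$ we no longer have
$T^*U=\Higgs_G^{\leq\theta}$ in general, so we appeal directly to Theorem~\ref{t:criterion}.

\ssec{The positive cases}

\begin{lem} \label{l:saturated}
Suppose that every $(E,\phi)\in\Higgs_G^{\leq\theta}$ that receives a non-zero map of Higgs bundles from a point of $T^*U$
has $E\in U$. Then $U$ is miraculous.
\end{lem}

\begin{proof}
The existence of a non-zero map is a closed condition on pairs of Higgs bundles with poles. It holds on the orbit relation of
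Sect.~\ref{sss:level}. By Proposition~\ref{p:orbit}, it holds on $\Lambda_{\Bun_G}$, in both directions. Hence
$$\Lambda_U=\Lambda_{\Bun_G}\cap(\Higgs_G^{\leq\theta}\times T^*U).$$
The right side is closed in $\Higgs_G^{\leq\theta}\times_{\Hitch_G}T^*U$. Now apply Proposition~\ref{p:Higgs} and Theorem~\ref{t:criterion}.
\end{proof}

A map of full rank between bundles of the same degree is an isomorphism. So in applying the lemma we need only consider maps of smaller rank.

\sssec{Proof of Theorem \ref{t:range}(a)}

Write $\theta=(\theta_1,\theta_2)$. Let $E'\to E$ be a map of rank one as in the lemma, with $E'\in U$. Its image is a quotient of $E'$, so it has degree
$\geq\theta_2$. Its saturation $L\subset E$ is $\phi$-invariant, so $\theta_2\leq\deg L\leq\theta_1$.
Then both $L$ and $E/L$ have degree $\leq\theta_1$, and $E\in U$. \qed

\sssec{The ``if'' part of Theorem \ref{t:range}(b)}

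Let $\theta=0$. Then $U=Z/H$ has a projective good moduli space. The stack $T^*Z/H$ is affine over $U$, so it has a good moduli space
$B$, which is a separated scheme. Thus $U$ is Hitchin-proper for the map $T^*U\to B$.

Now let $\min(a-b,b-c)\geq2g-3$. We may assume $g\geq2$, since otherwise $\theta$ is deep.
Let $(E,\phi)\in\Higgs_G^{\leq\theta}$ with $E\notin U$. Write the type of $E$ as
$\lambda=\theta+c_1\alpha_1+c_2\alpha_2$, and choose $\{i,j\}=\{1,2\}$ with $c_i\geq c_j$. Then $c_i>0$, and
$$\langle\lambda,\check\alpha_i\rangle=\langle\theta,\check\alpha_i\rangle+2c_i-c_j>0.$$
So $E$ has a Harder--Narasimhan subbundle $E_i$ of rank $i$, and $c_i$ is an integer.

Since $c_i>0$, the subbundle $E_i$ is not $\phi$-invariant. Therefore
$\langle\lambda,\check\alpha_i\rangle\leq2g-2$. This forces $c_1=c_2=1$, and then the argument applies to both indices. Hence
$$\theta=(2g-3)(1,0,-1),\qquad\lambda=(2g-2)(1,0,-1),$$
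and neither $E_1$ nor $E_2$ is invariant. For degree reasons, $\phi(E_1)\subset E_2\otimes\Omega_X$.

It follows that an invariant line is not contained in $E_2$, and an invariant plane does not contain $E_1$. In both cases its degree is
$\leq2-2g$. On the other hand, every quotient of a bundle in $U$ has degree $\geq3-2g$. So $(E,\phi)$ receives no non-zero map from $T^*U$, and
Lemma~\ref{l:saturated} applies. \qed

\ssec{The negative cases}

\sssec{}

Let $G=SL_3$, $\theta\neq0$ and $\min(a-b,b-c)\leq2g-4$. Passing to dual bundles if necessary, we may assume $a-b\leq b-c$. Then
$$a-b\leq2g-4,\qquad b>c.$$
A bundle lies in $U$ if and only if its line subbundles have degree $\leq a$ and its line quotients have degree $\geq c$.
We assume that $U$ is miraculous and derive a contradiction.

\sssec{}

Let $M=GL_2$ and $V=\Bun_M^{\leq(a,b)}$. For $F$ of degree $a+b$ put $L=(\det F)^{-1}$, so that $\deg L=c$. The stacks $\Bun_P$ and $\Bun_{P^-}$
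classify, in this degree, extensions
$$0\to F\to E\to L\to0\qquad\text{and}\qquad0\to L\to E\to F\to0.$$
Let $\sfp,\sfp^-$ and $\sfq,\sfq^-$ be the maps that remember $E$ and $F$, respectively.

We have $\sfp^{-1}(U)=\sfq^{-1}(V)$. This stack is proper over $U$, because a non-zero map from $E\in U$ to a line bundle of degree $c$ is
surjective. Also, $\sfp^-$ maps $(\sfq^-)^{-1}(V)$ into $U$.

We now use Gaitsgory's functional equation \cite[Theorem 4.1.2]{Ga1}:
$$\on{Eis}_!\circ\psId_{\Bun_M,!}\simeq\psId_{\Bun_G,!}\circ\on{Eis}^-_{\co,*}.$$
Evaluate it on objects coming from $V$, and restrict to $U$. By the description of $\on{Eis}^-_{\co,*}$ in \cite[Sect.~1.5]{Ga1}, we get
$$\sfp_*\circ\sfq^*\circ\psId_{V,!}\simeq\psId_{U,!}\circ\sfp^-_*\circ(\sfq^-)^!.$$
The left side preserves coherence, by Theorem~\ref{t:range}(a). Therefore
\begin{equation} \label{e:Eis coh}
\sfp^-_*\circ(\sfq^-)^!:\Dmod(V)\to\Dmod(U)\quad\text{preserves coherence.}
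\end{equation}

\sssec{}

We will test \eqref{e:Eis coh} using Laumon's compactification of $\sfp^-$ \cite{La}. For a chart $S\to U$, let $\pi:Q\to S$ be the
relative Quot scheme of invertible subsheaves $L'\subset E$ of degree $c$. The map $\pi$ is projective.

Let $\CC$ be the stack of coherent sheaves on $X$ of rank $2$ and degree $a+b$, rigidified by the scalars. It is smooth of dimension $4(g-1)+1$.
The assignment $L'\mapsto E/L'$ is a smooth map $r:Q\to\CC$. Denote its relative tangent bundle by $\CT$.

Let $j:\overline V\hookrightarrow\CC$ be the image of $V$, and let $\CC'\subset\CC$ be the smooth stratum of bundles of type $(a+1,b-1)$. It is open in
$\CC\setminus\overline V$. We replace $\CC$ by a quasi-compact open containing $\overline V$, $\CC'$ and $r(Q)$.

Consider the continuous functor
$$\Psi=\pi_*\circ r^!\circ\ind:\on{QCoh}(\CC)\to\Dmod(S).$$
The object $\Psi(\CO_\CC)$ is coherent. So is $\Psi(j_*\CO_{\overline V})$, by \eqref{e:Eis coh} applied to the pull-back to $V$ of
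$\ind(\CO_{\overline V})$. Let $I$ be the ideal of the reduced complement of $\overline V$. Taking the fiber of $\CO_\CC\to j_*\CO_{\overline V}$, we see that
\begin{equation} \label{e:loc coh}
\underset{n}{\on{colim}}\ \Psi\big(R\mathcal Hom(\CO/I^n,\CO)\big)\quad\text{is coherent.}
\end{equation}

\sssec{}

For a coherent sheaf $\CV$ on $\CC$, the object $\Psi(\CV)$ is the direct image of the relative Spencer complex
$r^*\CV\otimes\bigwedge^\bullet\CT\otimes\pi^*D_S$; see \cite[Sect.~6.3]{DrGa1}. Filter this complex by order.
The associated graded is the tensor product of $r^*\CV$ with the Koszul complex of the section $\sigma$ of $\CT^\vee$
over $Q\times_ST^*S$ that is defined by $d\pi:\CT\to\pi^*T_S$.

The geometric input is the following lemma, proved in Sect.~\ref{ss:covector}.

\begin{lem} \label{l:covector}
For a suitable chart $S$ there is $\eta\in T^*S$ such that:
\begin{enumerate}
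\item[(1)] $\sigma$ has exactly one zero $(w,\eta)$ over $\eta$, and $r(w)\in\CC'$;
\item[(2)] the restriction of $\sigma$ to $r^{-1}(\CC')\times_ST^*S$ is a regular section at $(w,\eta)$.
\end{enumerate}
\end{lem}

\sssec{}

Call a $D_S$-module \emph{negligible} if $\eta$ lies in the singular support of none of its coherent submodules. Such modules form a Serre
subcategory closed under filtered colimits.

By (1), the zero locus of $\sigma$ is finite over a neighborhood of $\eta$. So Lemma~\ref{l:Rees} has two consequences.
If $\CV$ vanishes near $r(w)$, all cohomologies of $\Psi(\CV)$ are negligible. If near $r(w)$ the sheaf $\CV$ is a non-zero vector bundle on $\CC'$,
then by (2) exactly one cohomology of $\Psi(\CV)$ is not negligible, and its degree does not depend on $\CV$.

Near $r(w)$, the complex $R\mathcal Hom(I^n/I^{n+1},\CO)$ is a non-zero vector bundle on $\CC'$, placed in degree $\on{codim}\CC'$.
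Hence, modulo negligible modules, the terms of \eqref{e:loc coh} lie in a single degree, and each transition map is injective and not surjective.
The cohomology of the colimit in that degree is therefore not Noetherian.

This contradicts \eqref{e:loc coh} and completes the proof of Theorem~\ref{t:range}. \qed

\ssec{Proof of Lemma \ref{l:covector}} \label{ss:covector}

\sssec{}

At a point $L'\subset E$, the image of $\CT$ in $T_S$ consists of the vectors whose Kodaira--Spencer class comes from $\Ext^1(E/L',L')$.
By Serre duality, $\sigma$ vanishes exactly when the covector comes from a Higgs field on $E$ that preserves $L'$.

\sssec{}

Since $a-b+2\leq2g-2$, we can choose line bundles $A$ and $A'$, of degrees $a+1$ and $b-1$, and a non-zero map
$s:A\to A'\otimes\Omega_X$. The line bundle $A\otimes A'^{-1}\otimes\Omega_X$ has degree $\geq2g$. So it has a section $t$ whose zeros are
simple and disjoint from those of $s$. Set
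$$F=A\oplus A',\qquad\phi=\begin{pmatrix}0&t\\ s&0\end{pmatrix},\qquad L=(\det F)^{-1}.$$
As $st$ is not a square, $F$ has no $\phi$-invariant line subbundle.

We have
$$\dim\Ext^1(A,L)=g+a-c>b-c\geq\dim\Ext^1(A',L\otimes\Omega_X).$$
So there is a non-zero $e\in\Ext^1(A,L)$ with $e\circ t=0$. Let $0\to L\to E\to F\to0$ be the extension with class $(e,0)$.
Then $\phi$ lifts to a map $F\to E\otimes\Omega_X$. This gives a traceless Higgs field $\psi$ on $E$ that kills $L$ and induces $\phi$.

A line subbundle of $E$ of degree $>a$ would split $e$. The line quotients of $E$ have degree $\geq\min(c,b-1)=c$. Hence $E\in U$.
Choose a chart through $E$, and let $\eta$ be the covector defined by $\psi$.

A $\psi$-invariant invertible subsheaf of $E$ maps to zero in $F$. If its degree is $c$, it equals $L$. This proves (1).

\sssec{}

For (2), let $m=\on{codim}\CC'$. The scheme $r^{-1}(\CC')\times_ST^*S$ is smooth, and $\CT$ has rank $\dim Q-\dim\CC$.
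So it suffices to show that, at $(w,\eta)$, the zero locus of $\sigma$ on this scheme has dimension at most
\begin{equation} \label{e:expected}
\dim S+\dim\CC-m=\dim S+4(g-1)+1-m.
\end{equation}

The Higgs bundle $(F,\phi)$ is stable, so $\Higgs_{GL_2}$ is smooth of dimension $8(g-1)+1$ at this point. We claim that its projection
to $\CC$ is transversal to $\CC'$ there. By Serre duality, this means that no non-zero element of $\Hom(A',A\otimes\Omega_X)$ has the form
$[u,\phi]$ with $u\in\on{End}(F)$. Any such $u$ is upper triangular, and
$$\left[\begin{pmatrix}x&z\\0&y\end{pmatrix},\phi\right]=\begin{pmatrix}zs&(x-y)t\\(y-x)s&-zs\end{pmatrix}.$$
This is strictly upper triangular only when it is zero, which proves the claim.

Thus the Higgs bundles over $\CC'$ have dimension $8(g-1)+1-m$ at $(F,\phi)$. The Higgs extensions of $(F,\phi)$ by $(L,0)$ are governed by the complex
$F^\vee\otimes L\to F^\vee\otimes L\otimes\Omega_X$. Its second hypercohomology vanishes, since $F$ has no invariant line. So these extensions form a
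stack of dimension $4(g-1)$. Finally, the chart has relative dimension $\dim S-8(g-1)$.

The sum of these three numbers bounds the dimension of the zero locus, and it equals \eqref{e:expected}. \qed

\end{document}
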